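\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\HH{\mathbb H}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\cG{\mathcal G}
\def\cO{\mathcal O}
\def\cS{\mathcal S}
\def\eps{\varepsilon}

\begin{document}
\sloppy

\title{\bf Transcendence for random walks on surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma_k$ be the fundamental group of a closed orientable surface of genus $k\geq 2$, with its standard generators. We prove that the drift of the nearest-neighbor random walk on $\Gamma_k$ is not an algebraic function of the transition probabilities, and not even a D-finite one. We then consider any finitely generated group containing $\Gamma_k$, and the symmetric walks supported by a large enough finite set. The spectral radius is not an algebraic function of the step distribution, and the Green function of a generic walk is not D-finite. If the group is hyperbolic, the drift is not algebraic for any word metric. This proves a conjecture of Gou\"ezel and Lalley for generic walks with large support. Among hyperbolic groups which are Coxeter groups, $3$-manifold groups or limit groups, it follows that the virtually free ones are exactly those on which all finite range Green functions are algebraic.
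\end{abstract}

\smallskip

\textsl{AMS classification (2020):} Primary 60B15, 60J10; Secondary 20F67, 05A15, 15B48.

\section{Introduction}

The main quantities attached to a nearest-neighbor random walk (NNRW) on a free group, or on a free product of finite groups, are obtained by solving finitely many polynomial equations, see \cite{DyMa,SaSt,woes}. Mairesse and Math\'eus \cite{MaMa} use one such system, the {\em Traffic Equations}, to get closed formulas for the drift, with the aim of enlarging the small stock of tractable models. More generally, any finitely supported walk on a virtually free group has an algebraic Green function \cite{woes87}. All these results depend on the Cayley graph being cut by finite sets.

\medskip

The natural question is whether exact solvability extends to one-ended hyperbolic groups, and surface groups are the test case. Qualitatively, they behave like free groups: the drift is analytic \cite{HMM,goue}, and symmetric walks obey the same local limit theorem \cite{GoLa}. Nevertheless, the answer is believed to be negative. Sarnak asked whether the spectral radius of the simple random walk in genus $2$ is transcendental, see \cite{GrHa} and \cite[Section 6]{BoOs}. Gou\"ezel and Lalley \cite[Section 1.4]{GoLa} conjectured that symmetric finite range walks on cocompact Fuchsian groups have non-algebraic Green functions. Non-D-finite Green functions are known on products of free groups and on amenable groups \cite{GaPa,BeMi}, and some finitely presented groups have a transcendental spectral radius \cite{BoOs}. On a surface group, as far as we know, no walk was known to have a non-algebraic Green function, and algebraic formulas for the drift or the spectral radius had not been ruled out.

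\medskip

We rule them out. Let $\Gamma_k$ be the surface group of genus $k\geq 2$.

\medskip

{\em Section \ref{se-poles}} - For a NNRW on a free group, the Green kernel along the powers of a generator is a geometric sequence. We show that on $\Gamma_k$ its generating series is meromorphic with infinitely many poles (Theorem \ref{th-poles}). All the other results are deduced from this.

\medskip

{\em Section \ref{se-nn}} - The drift of the NNRW on $\Gamma_k$ is not a D-finite function of the transition probabilities (Theorem \ref{th-nn}). In particular, no finite system of polynomial equations can play the role of the Traffic Equations.

\medskip

{\em Section \ref{se-rho}} - Let $\Gamma$ be any group containing $\Gamma_k$, with a finite symmetric generating set $S$ containing the nontrivial elements of length at most $3$ of $\Gamma_k$. The spectral radius is not an algebraic function of the symmetric measure $\mu$ on $S$ (Theorem \ref{th-rho}). For every generic $\mu$, hence for almost every $\mu$, the Green function is not D-finite (Corollary \ref{co-green}). This applies to all cocompact Fuchsian groups, and it characterizes virtually free groups within several classes (Corollary \ref{co-char}).

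\medskip

{\em Section \ref{se-drift}} - On any hyperbolic group containing $\Gamma_k$, for any word metric, the drift is not an algebraic function of the symmetric measure $\mu$ as soon as the support is large enough (Theorem \ref{th-drift}).

\medskip

These results concern functions of the step distribution, or generic step distributions. They do not settle Sarnak's question, which is about a single number, nor the Gou\"ezel--Lalley conjecture for the simple random walk.

\medskip

We borrow several tools. Total positivity for planar networks is due to Colin de Verdi\`ere and to Curtis, Ingerman, Mooers and Morrow, see \cite{CIM}, and we use it in the form given by Fomin \cite{fomi}. Section \ref{se-rho} relies on the potential theory of \cite{GoLa} and on Sullivan's shadow argument, see \cite{coor}. In Section \ref{se-drift}, the length is replaced by a biharmonic function, as is done for quasimorphisms in \cite{BjHa} after Burger and Monod. Another formula for the derivative of the drift is given by Mathieu \cite{math}. Kosenko and Tiozzo \cite{KoTi} also decompose the Green kernel along the axis of an element, in order to prove that the harmonic measure is singular.

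\section{Preliminaries}\label{se-prel}

\paragraph{Notations.}
The unit of a group $\Gamma$ is denoted by $1$. Real functions $b\in\ell^1(\Gamma)$ are written as sums $\sum_x b(x)x$ and multiplied by convolution. Set $b^*(x)=b(x^{-1})$, and call $b$ {\em symmetric} if $b=b^*$. Let $\|b\|$ be the norm of left convolution by $b$ on $\ell^2(\Gamma)$. It is unchanged if $\Gamma$ is replaced by a larger group. For symmetric $b$, let $\lambda(b)$ be the maximum of the spectrum of this operator. If moreover $b\geq 0$, then $\lambda(b)=\|b\|$. For a function $f$ on $\Gamma$, set
\[
f[b]=\sum_x b(x)f(x)\:.
\]
Constants denoted by $C$ may change from line to line.

\subsection{Random walks on groups}

Let $\mu$ be a finitely supported probability on $\Gamma$, and let $(X_n)_n$ be the random walk with $X_0=1$ and transitions $P(x,y)=\mu(x^{-1}y)$. Given a word length $|\cdot|$, the {\em drift} and the {\em Green function} are
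\[
\gamma(\mu)=\lim_n \frac{\EE|X_n|}{n}=\inf_n \frac{\EE|X_n|}{n}\:,\qquad
\cG_\mu(y)=\sum_{n\geq 0}\mu^n(1)\,y^n\:.
\]
The {\em spectral radius} $\rho(\mu)$ is the inverse of the radius of convergence of $\cG_\mu$.

For a finite symmetric generating set $S$, let $\cS(S)$ be the convex set of symmetric probabilities on $S$ whose support generates $\Gamma$. By Kesten \cite{kest}, we have $\rho(\mu)=\|\mu\|$ on $\cS(S)$, and $\rho(\mu)<1$ if $\Gamma$ is non-amenable. As coordinates on $\cS(S)$, take the masses of all the sets $\{s,s^{-1}\}$ but one. Call $\mu$ {\em generic} if its coordinates are algebraically independent over $\Q$. Lebesgue almost every $\mu$ is generic.

\subsection{Algebraic and D-finite functions}\label{sse-alg}

Let $D\subset\R^d$ be a convex semi-algebraic set with nonempty interior. A continuous function $f$ on $D$ is {\em algebraic} if $P(x,f(x))=0$ on $D$ for some polynomial $P\neq 0$. Such a function is semi-algebraic. Indeed, take $P$ square-free and remove the zeros of its leading coefficient and of its discriminant. On each of the finitely many remaining components, $f$ is the $j$-th real root of $P$ for a fixed $j$, and the graph of $f$ is the closure of these pieces.

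By the Tarski--Seidenberg Theorem, restrictions, compositions, infima, limits and one-sided derivatives of semi-algebraic functions are semi-algebraic. Every semi-algebraic function satisfies a nontrivial polynomial identity. See \cite[Chapter 2]{BCR}.

An analytic function is {\em D-finite} if its partial derivatives of all orders span a finite-dimensional space over the rational functions. In one variable, this means that it solves a nontrivial linear differential equation with polynomial coefficients, so its analytic continuations have only finitely many singular points. Algebraic analytic functions are D-finite. Substituting algebraic germs into a D-finite germ gives a D-finite germ \cite{lips}.

\subsection{Surface groups and walls}\label{sse-walls}

Fix $k\geq 2$ and set
\[
\Gamma_k=\langle\, a_1,b_1,\dots,a_k,b_k \mid a_1b_1a_1^{-1}b_1^{-1}\cdots a_kb_ka_k^{-1}b_k^{-1}\,\rangle\:.
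\]
Let $\Sigma=\{a_i^{\pm1},b_i^{\pm1}\}$, $\nu=\sum_{s\in\Sigma}s$, and $a=a_1$. Let $B_n$ be the ball of radius $n$ for the length $|\cdot|_\Sigma$. The Cayley graph is the $1$-skeleton of the tiling of $\HH^2$ by regular $4k$-gons, with $4k$ tiles at each vertex. The nontrivial elements of $\Gamma_k$ act as hyperbolic translations.

For $0<z\leq 1/(4k)$, give the weight $z^\ell$ to each edge path of length $\ell$. Let $G(x,y)=G_z(x,y)$ be the total weight of the paths from $x$ to $y$. Those of length $\ell$ contribute at most $\theta^\ell$, where $\theta=z\|\nu\|<1$.

\medskip

A {\em wall} is the perpendicular bisector of an edge. It crosses each tile that it meets through the midpoints of two opposite sides, and the reflection in it preserves the tiling. Given a wall $W$, list in order the edges $[x_n,y_n]$, $n\in\Z$, that it crosses, with all the $x_n$ in one half-plane $H$ and all the $y_n$ in the other one, $H'$. We need three facts.

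First, the graph distance satisfies
\begin{equation}\label{eq-side}
d(v,y_n)=d(v,x_n)+1\qquad\text{for every vertex } v\in H\:.
\end{equation}
To see this, take a shortest path from $v$ to $y_n$, delete its first edge crossing $W$, and reflect what follows.

Second, the translation along $W$ which sends each $x_n$ to $x_{n+1}$ preserves the tiling. It is the product of the reflections in the line carrying $[x_0,y_0]$ and in the perpendicular to $W$ at the center of the next tile.

Third, an element of $\Gamma_k$ sending one edge of $W$ to another one preserves $W$. So the stabilizer of $W$ is generated by an element $w$ with $wx_n=x_{n+L}$ for some $L\geq 1$. When $W$ runs over representatives of the orbits of walls, the edges $[x_j,y_j]$, $0\leq j<L$, represent each orbit of unoriented edges exactly once.

\section{Surface Groups Have Infinitely Many Decay Rates}\label{se-poles}

In this section, $z\in(0,1/(4k)]$ is fixed.

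\begin{definition}[Periodic line]
A {\em periodic line} is a sequence $x_n=\tau^nx_0$, $n\in\Z$, where $\tau$ is a hyperbolic translation preserving the tiling, and $x_0,x_1$ are vertices of a common tile.
\end{definition}

Examples are $(a^n)_n$ and the sequence $(x_n)_n$ bordering a wall. Let $p:\HH^2\to\R$ be the orthogonal projection on the axis of $\tau$, scaled so that $p(x_n)=n$. Let $\Delta$ be the union of the geodesic segments $[x_n,x_{n+1}]$, which are edges or diagonals of tiles. Then $p$ maps $\Delta$ homeomorphically onto $\R$, and $\Delta$ cuts $\HH^2$ into two open sides.

Fix a side $U$. An {\em excursion} is an edge path of positive length whose endpoints are among the $x_n$ and whose other points lie in $U$. Let $c_n$ be the total weight of the excursions from $x_0$ to $x_n$. We have $c_{-n}=c_n$, by reversing and translating. An edge changes $p$ by a bounded amount, so $G(x_0,x_n)$ and $c_n$ decay exponentially.

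\begin{proposition}\label{pr-moments}
There is a finite positive measure $\sigma$ on $[0,1)$ such that
\[
\forall n\geq 1,\qquad c_n=\int u^{n-1}\,d\sigma(u)\:.
\]
Its support consists of $0$ and of an infinite sequence $u_1>u_2>\cdots$ tending to $0$.
\end{proposition}

\begin{proof}
{\em Existence.} Let $0\leq i_1<\dots<i_N$ and $1\leq j_1<\dots<j_N$. Consider the network made of the vertices and edges lying in $U$, together with sources $x_{-i_l}$ having only outgoing edges, and sinks $x_{j_m}$ having only incoming edges. Its walks from sources to sinks are the excursions. Fomin's identity \cite[Theorem 6.1]{fomi} states that
\begin{equation}\label{eq-fomin}
\det\bigl(c_{i_l+j_m}\bigr)_{l,m}=\sum_{\pi}\operatorname{sgn}(\pi)\sum_{\omega_1,\dots,\omega_N}z^{|\omega_1|+\dots+|\omega_N|}\:.
\end{equation}
Here $\pi$ is a permutation, $\omega_l$ is an excursion from $x_{-i_l}$ to $x_{j_{\pi(l)}}$, and for $l<m$ the walk $\omega_m$ avoids the loop erasure of $\omega_l$. The loop erasures are then disjoint arcs in the topological half-plane $\overline U$. This forces $\pi$ to be the identity. So the determinant is non-negative, and it is positive if the sources can be joined to the sinks by disjoint excursions.

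In particular, the symmetric matrices $(c_{i+j+1})_{i,j\geq0}$ and $(c_{i+j+2})_{i,j\geq0}$ have non-negative principal minors, so they are positive semi-definite. By Stieltjes' moment theorem, $(c_{n+1})_{n\geq0}$ is the sequence of moments of a positive measure $\sigma$ on $[0,\infty)$. By exponential decay, the support is a compact subset of $[0,1)$.

\medskip

{\em The support is infinite.} Take a circle of large radius $R$ centered at the point of the axis where $p=0$. Replacing its arcs by paths in the boundaries of the tiles, we get a closed edge path which follows the circle at a distance bounded independently of $R$. The two points of the circle where $p=0$ are far from $\Delta$, on opposite sides. Start near the one lying in $U$, and follow the edge path in both directions until it first meets $\Delta$. This happens once along each of the half-circles $p<0$ and $p>0$, at a bounded distance from the axis, hence where $|p|$ is large. We get an excursion from some $x_{-i}$ to some $x_j$, with $i,j>0$, staying close to the circle.

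With $N$ radii far apart, we get $N$ disjoint excursions, and thus a nonzero minor of size $N$ in \eqref{eq-fomin}. Hence the support of $\sigma$ has at least $N$ points, for every $N$.

\medskip

{\em The support accumulates only at $0$.} Let $\eps>0$. Call an edge {\em long} if its image under $p$ has length greater than $\eps$, and {\em short} otherwise. At distance $r$ from the axis, the orthogonal projection contracts lengths by a factor of at least $\cosh r$. So the long edges stay near the axis and form finitely many $\tau$-orbits. Choose $K\geq1$ such that no real number lies in the image of more than $K$ long edges. Set $N=2K$ and $D_n=\det(c_{n+i+j})_{0\leq i,j<N}$.

Consider a family contributing to $D_n$ in \eqref{eq-fomin}. Its $2K$ loop erasures are disjoint, and the image of each of them covers $[0,n]$. So every point of $[0,n]$ is covered by at least $K$ of their short edges, and the family has at least $Kn/\eps$ edges. Therefore
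\[
D_n\leq\sum_{\ell_1+\dots+\ell_N\geq Kn/\eps}\theta^{\ell_1+\dots+\ell_N}
\leq(1-\sqrt\theta\,)^{-N}\bigl(\theta^{1/(4\eps)}\bigr)^{Nn}\:.
\]
On the other hand, Heine's formula for Hankel determinants gives
\[
D_n=\frac1{N!}\int (v_1\cdots v_N)^{n-1}\prod_{l<m}(v_l-v_m)^2\,d\sigma(v_1)\cdots d\sigma(v_N)\:.
\]
Letting $n\to\infty$, we see that fewer than $N$ points of the support exceed $\theta^{1/(4\eps)}$. This threshold tends to $0$ with $\eps$.
\end{proof}

Summing geometric series, we get for $|t|=1$:
\begin{equation}\label{eq-E}
\sum_{n\in\Z}c_nt^n=E(t+t^{-1})\:,\qquad E(s)=c_0+\int\frac{s-2u}{1+u^2-us}\,d\sigma(u)\:.
\end{equation}

\begin{lemma}\label{le-pick}
Let $E$ have the form \eqref{eq-E}, where $\sigma$ is any finite positive measure with a support as in Proposition \ref{pr-moments}. Let $c>E(2)$. Then $1/(c-E(t+t^{-1}))$ is meromorphic on $\C\setminus\{0\}$, and its poles form an unbounded subset of $(0,\infty)$.
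\end{lemma}

\begin{proof}
The function $E$ is meromorphic on $\C$, with simple poles at the points $u_j+1/u_j>2$, which tend to infinity. The integrand is a real M\"obius function of $s$ with determinant $1-u^2>0$. So $E$ is non-real off the real axis, and increasing on each real interval without poles. Hence $E(s)=c$ has no solution outside $(2,\infty)$, and it has one between any two consecutive poles. Finally, $t+t^{-1}>2$ implies $t>0$.
\end{proof}

Given a wall, set $g_n^\pm=G(x_0,x_n)\pm G(x_0,y_n)$. By the symmetries of the tiling, these numbers do not depend on the wall. Define
\[
\Phi(t)=\Phi_z(t)=\sum_{n\in\Z}G(1,a^n)\,t^n\:,\qquad \Phi^\pm(t)=\sum_{n\in\Z}g_n^\pm\, t^n\:.
\]
The three series converge near the unit circle. On a free group, the analog of $\Phi$ is rational, with two poles.

\begin{theorem}\label{th-poles}
Each of $\Phi$, $\Phi^+$, $\Phi^-$ extends meromorphically to $\C\setminus\{0\}$, and its poles form an unbounded subset of $(0,\infty)$. The functions $\Phi^+$ and $\Phi^-$ have no common pole.
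\end{theorem}

\begin{proof}
Set $s=t+t^{-1}$. Cut a path from $1$ to $a^n$ at its visits to $\langle a\rangle$. Each piece is an edge of the line or an excursion in one of its two sides. If $E_1,E_2$ are the functions \eqref{eq-E} of the two sides, we get
\[
\Phi(t)=\sum_{m\geq0}\bigl(zs+E_1(s)+E_2(s)\bigr)^m\:.
\]
The function $zs+E_1+E_2$ has the form \eqref{eq-E}, the term $zs$ being an atom at $u=0$. Its value at $s=2$ is less than $1$, since $\Phi(1)<\infty$. Lemma \ref{le-pick} applies.

For a wall $W$, let $U$ be the side of the line $(x_n)_n$ which does not contain $W$. Cut a path at its visits to the vertices $x_n,y_n$. Each piece is an excursion in $U$, the mirror image of one, or an edge crossing $W$. The sign in $g_n^\pm$ records the parity of the number of crossings. Hence
\[
\Phi^\pm(t)=\sum_{m\geq0}(E(s)\pm z)^m=\frac1{1\mp z-E(s)}\:,
\]
and $E(2)<1-z$ since $\Phi^+(1)<\infty$. Lemma \ref{le-pick} applies again. A common pole would require $1-z=1+z$.
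\end{proof}

\section{The Drift of Nearest-Neighbor Walks}\label{se-nn}

In this section, the length is $|\cdot|_\Sigma$. The variable $t$ above does not appear in the definition of a random walk. We make it appear by tilting the walk with a character.

Let $\chi:\Gamma_k\to(0,\infty)$ be a homomorphism. Set $z=1/\sum_{s\in\Sigma}\chi(s)\leq1/(4k)$, and $\mu_\chi(s)=z\chi(s)$ for $s\in\Sigma$. Given a wall $W$, with $w$ and $L$ as in \S\ref{sse-walls}, set
\[
A_W^\pm(\zeta)=\frac1L\Bigl[\sum_{j=0}^{L-1}\bigl(\chi(y_j)\mp\chi(x_j)\bigr)\zeta^{-j}\Bigr]
\Bigl[\sum_{j=0}^{L-1}\bigl(\chi(y_j)^{-1}\mp\chi(x_j)^{-1}\bigr)\zeta^{j}\Bigr]\:.
\]

\begin{proposition}\label{pr-formula}
With $W$ running over representatives of the orbits of walls, we have
\begin{equation}\label{eq-formula}
\gamma(\mu_\chi)=1-z^2\sum_W\ \sum_{\zeta^L=\chi(w)}\bigl[A_W^+(\zeta)\Phi^+(\zeta)+A_W^-(\zeta)\Phi^-(\zeta)\bigr]\:.
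\end{equation}
\end{proposition}

\begin{proof}
Write $\mu=\mu_\chi$. For adjacent $x,y$, we have $P(x,y)=z\chi(y)/\chi(x)$. So the expected number of visits to $y$ starting from $x$ is $G(x,y)\chi(y)/\chi(x)$. It decays exponentially in $d(x,y)$, because $\mu$ dominates a positive multiple of $\nu$, so that $\|\mu\|<1$. Hence all the series below converge absolutely.

Fix a wall. Counting the expected crossings in both directions, for the walk started at $v$, we get
\[
\lim_n\PP_v\{X_n\in H'\}=\mathbf 1_{H'}(v)+\frac{zJ(v)}{\chi(v)}\:,\qquad
J(v)=\sum_{j\in\Z}\bigl[G(v,x_j)\chi(y_j)-G(v,y_j)\chi(x_j)\bigr]\:.
\]
We have $\EE|X_{n+1}|-\EE|X_n|=\sum_s\mu(s)\,\EE[d(1,sX_n)-d(s,sX_n)]$. By \eqref{eq-side}, the difference of distances is $-1$ if the wall of the edge $[1,s]$ separates $sX_n$ from $s$, and it is $+1$ otherwise. Let $n\to\infty$, and group $s$ with $s^{-1}$. This gives $\gamma=1-2\sum_W\sum_{i=0}^{L-1}\kappa_i$, where
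\begin{align*}
\kappa_i&=P(y_i,x_i)\lim_n\PP_{x_i}\{X_n\in H'\}+P(x_i,y_i)\lim_n\PP_{y_i}\{X_n\in H\}\\
&=z^2\Bigl[\frac{J(x_i)}{\chi(y_i)}-\frac{J(y_i)}{\chi(x_i)}\Bigr]\:.
\end{align*}
Set $u_j^\pm=\chi(y_j)\mp\chi(x_j)$ and $J_i^\pm=\sum_jg^\pm_{j-i}u_j^\pm$. The kernel $G$ is invariant under the reflection in $W$ and the translation along $W$. Hence $2J(x_i)=J_i^++J_i^-$ and $2J(y_i)=J_i^+-J_i^-$, so that
\[
2\kappa_i=z^2\sum_\pm\bigl(\chi(y_i)^{-1}\mp\chi(x_i)^{-1}\bigr)J_i^\pm\:.
\]
Since $u^\pm_{j+L}=\chi(w)u^\pm_j$, finite Fourier inversion gives $u_j^\pm=\sum_{\zeta^L=\chi(w)}\hat u^\pm(\zeta)\zeta^j$, where $\hat u^\pm(\zeta)=L^{-1}\sum_{j=0}^{L-1}u_j^\pm\zeta^{-j}$. Thus $J_i^\pm=\sum_\zeta\hat u^\pm(\zeta)\zeta^i\Phi^\pm(\zeta)$. Summing over $i$ gives \eqref{eq-formula}.
\end{proof}

The drift is real analytic on the open simplex of probabilities with support $\Sigma$, see \cite{HMM,goue}.

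\begin{theorem}\label{th-nn}
Let $k\geq2$. The drift of the NNRW on $(\Gamma_k,\Sigma)$, as a function of $(\mu(s))_{s\in\Sigma}$, is not D-finite on any nonempty open subset of the simplex. In particular, it is not algebraic.
\end{theorem}

\begin{proof}
Take $\chi(a_1)=\alpha$, $\chi(b_1)=\beta$, and $\chi(a_i)=\chi(b_i)=1$ for $i\geq2$, subject to
\begin{equation}\label{eq-curve}
\alpha+\alpha^{-1}+\beta+\beta^{-1}=5\:.
\end{equation}
Then $z=1/(4k+1)$, so the functions $\Phi^\pm$ do not vary along this curve.

Let us compute the numbers $\chi(w)$. Opposite sides of a tile are $2k$ letters apart in the relator. So a wall crosses only edges labeled by letters $a_i$, or only edges labeled by letters $b_i$. Its image in the surface is a closed curve representing $w$, which crosses each of the loops $a_i,b_i$ at most once. Up to sign, the coefficient of $b_1$ in the homology class of $w$ is the intersection number with $a_1$, and the coefficient of $a_1$ is the intersection number with $b_1$. So, with suitable orientations, $\chi(w)=\beta$ for the orbit $W_1$ crossing the edges $a_1$, and $\chi(w)=\alpha$ for the orbit $W_2$ crossing the edges $b_1$. For all the other orbits, $\chi(w)=1$.

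Set $\beta=t^L$, where $L$ is the period of $W_1$. For $t$ near $1$, let $\alpha(t)>1$ solve \eqref{eq-curve}, and let $f(t)$ be the corresponding drift. Suppose that $\gamma$ is D-finite on an open set. By analyticity it is D-finite on the whole open simplex, so $f$ is D-finite, see \S\ref{sse-alg}.

By \eqref{eq-formula}, $1-f$ is a finite sum of terms $A(t)\Phi^\pm(\zeta(t))$, where $A$ and $\zeta$ are algebraic functions. So $f$ continues meromorphically along any path avoiding a certain finite set. Choose such a path ending with a half-line $[t_0,\infty)$, with $t_0$ large. On this half-line, \eqref{eq-curve} gives $\alpha<0$. So every root $\zeta$ in \eqref{eq-formula} is either a root of unity or not a positive real number, with one exception, the root $\zeta=t$ for $W_1$. By Theorem \ref{th-poles}, along the half-line,
\[
f(t)=-z^2\bigl[A^+_{W_1}\Phi^+(t)+A^-_{W_1}\Phi^-(t)\bigr]+\text{a holomorphic function.}
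\]
The algebraic function $A^-_{W_1}$ is positive at $t=1$, so its continuation has finitely many zeros. By Theorem \ref{th-poles} again, every large pole of $\Phi^-$ is a pole of $f$. Thus $f$ has infinitely many singular points, a contradiction.
\end{proof}

\begin{corollary}
No finite system of polynomial equations and inequalities, in the variables $\mu(s)$, $\gamma$, and finitely many auxiliary unknowns, determines the drift of the NNRW on $\Gamma_k$.
\end{corollary}

Indeed, such a system would make $\gamma$ semi-algebraic.

\section{Spectral Radius and Green Function}\label{se-rho}

Tilting by a character only rescales the return probabilities, so a different device is needed here. We conjugate $\mu$ by an element $Q$ of the group ring, which keeps the support bounded. Differentiating the spectral radius at the conjugated measure reveals a linear functional of $Q^{-1}$. When $\mu$ concentrates on $\{a,a^{-1}\}$, this functional becomes the series $\Phi$.

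\subsection{Degeneration to a cyclic subgroup}

For $(z,t)$ in $\Omega=(0,1/(8k))\times(1,2)$, set
\[
V=z\Bigl(ta+t^{-1}a^{-1}+\sum_{s\in\Sigma\setminus\{a^{\pm1}\}}s\Bigr)\:,\qquad Q=1+V\:.
\]
The total mass of $V$ is less than $2/3$. So $Q^{-1}=\sum_n(-V)^n$ has exponential tails, uniformly on $\Omega$. For a symmetric $\mu$ and a real $r$, we have
\begin{equation}\label{eq-conj}
r+Q^*(\mu-r)Q=\bigl[\mu-r(V+V^*)\bigr]+(\mu-rV^*)V+V^*\mu Q\:.
\end{equation}
This element is symmetric. Since $V+V^*\leq4z\nu$, the three terms are non-negative as soon as $r\geq0$ and $\mu\geq4rz\nu$.

\begin{lemma}\label{le-limit}
Let $(f_n)_n$ be functions on $\Gamma_k$ which satisfy $|f_n(x)|\leq C(1+|x|_\Sigma)$ and converge pointwise to $\mathbf 1_{\langle a\rangle}$. There is no sequence of nonzero polynomials $P_n$ of bounded degree such that, for each $n$, $P_n(z,t,f_n[Q^{-1}])=0$ on a nonempty open subset of $\Omega$.
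\end{lemma}

\begin{proof}
Each $f_n[Q^{-1}]$ is analytic on $\Omega$, so the identities would hold on all of $\Omega$. Normalize the $P_n$ and extract a nonzero limit $P$. By dominated convergence, $P(z,t,\sum_mQ^{-1}(a^m))=0$ on $\Omega$.

A word representing $a^m$ has exponent sum $m$ in $a$ and $0$ in the other generators. In particular its length has the parity of $m$. Hence $Q^{-1}(a^m)=(-t)^mG_z(1,a^m)$, and $P(z,t,\Phi_z(-t))=0$. Choose $z$ such that $P(z,\cdot,\cdot)\neq0$. Then $\Phi_z$ is algebraic and has finitely many poles. This contradicts Theorem \ref{th-poles}.
\end{proof}

Set $\mu_0=(a+a^{-1})/2$. The next lemma is how we recognize $\mathbf 1_{\langle a\rangle}$.

\begin{lemma}\label{le-indicator}
Let $\phi\geq0$ be a function on $\Gamma_k$ with $\phi(1)=1$ and $\phi[x\mu_0]=\phi[\mu_0x]=\phi(x)$ for all $x$. Assume that $\phi[b]\leq C\|b\|$ for all finitely supported $b\geq0$. Then $\phi=\mathbf 1_{\langle a\rangle}$.
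\end{lemma}

\begin{proof}
The sequences $\phi(xa^n)$ and $\phi(a^nx)$, $n\in\Z$, are affine and non-negative, hence constant. Let $x\notin\langle a\rangle$. The subgroup $\langle a,x\rangle$ has infinite index, as one sees in the abelianization, so it is free. It is not cyclic, since $a$ is not a proper power. So $\{a,x\}$ is a basis of it, and the elements $a^jxa^{-j}$, $1\leq j\leq N$, are a basis of a free group. Let $b$ be the sum of these elements and their inverses. Then $\|b\|=2\sqrt{2N-1}$ by \cite{kest}, while $\phi[b]\geq N\phi(x)$. Letting $N\to\infty$ gives $\phi(x)=0$.
\end{proof}

\subsection{The derivative of the spectral radius}

Fix $\mu\in\cS(\Sigma)$ and write $\rho=\rho(\mu)$. A function $h$ is {\em $\rho$-harmonic} if $h[x\mu]=\rho h(x)$ for all $x$. Set
\[
F(x)=\sum_n\rho^{-n}\mu^n(x)\Big/\sum_n\rho^{-n}\mu^n(1)\:.
\]
The sums are finite by non-amenability. We have $F(x^{-1})=F(x)$ and $F(xy)\geq F(x)F(y)$. Let $(\cdot|\cdot)$ be the Gromov product based at $1$, and let $\partial\Gamma_k$ be the circle at infinity. We use the following results of Gou\"ezel and Lalley \cite[Theorems 1.1, 1.3 and 1.6]{GoLa}.

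\begin{itemize}
\item[(a)] For $\xi\in\partial\Gamma_k$, the limit $K(x,\xi)=\lim_{y\to\xi}F(x^{-1}y)/F(y)$ exists. The circle is the Martin boundary and all its points are minimal. So every positive $\rho$-harmonic function is $\int K(\cdot,\xi)\,dm(\xi)$ for a unique finite measure $m$.
\item[(b)] Ancona's inequalities hold for $F$. Thus $K(x^{-1},\xi)\leq C_rF(x)$ when $(x^{-1}|\xi)\leq r$. (The bound $K(x^{-1},\xi)\geq F(x)$ holds for all $\xi$.)
\item[(c)] The sums $\sum_{|x|=n}F(x)^2$ have a positive limit. Thus $\sum_xF(x)^2=\infty$.
\end{itemize}

\begin{lemma}\label{le-unique}
There is at most one function $\phi\geq0$ on $\Gamma_k$ such that
\begin{equation}\label{eq-bih}
\phi(1)=1\:,\qquad \forall x,\quad \phi[x\mu]=\phi[\mu x]=\rho\,\phi(x)\:.
\end{equation}
\end{lemma}

\begin{proof}
The function $\phi(u^{-1}v)$ is $\rho$-harmonic in $u$ and in $v$. Let $m_u$ represent it as a function of $v$. By uniqueness in (a), $\sum_s\mu(s)m_{us}=\rho\,m_u$. So the $m_u$ are equivalent, and the density $dm_u/dm_1$ is, almost everywhere, a positive $\rho$-harmonic function of $u$. Applying (a) to it, we get a unique probability $m$ on $(\partial\Gamma_k)^2$ such that
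\[
\phi(u^{-1}v)=\int K(u,\xi)K(v,\xi')\,dm(\xi,\xi')\:.
\]
The left side is unchanged when $(u,v)$ is replaced by $(x^{-1}u,x^{-1}v)$. Also, $K(x^{-1}u,\xi)=K(u,x\xi)K(x^{-1},\xi)$. By uniqueness, for every Borel set $A$,
\begin{equation}\label{eq-conf}
m(xA)=\int_AK(x^{-1},\xi)K(x^{-1},\xi')\,dm\ \geq\ F(x)^2m(A)\:.
\end{equation}

We claim that $m$ is carried by the diagonal. Otherwise $m(I\times I')>0$ for two disjoint closed arcs $I,I'$. Let $O$ be an open neighborhood of a boundary point in $\Gamma_k\cup\partial\Gamma_k$, whose closure avoids $I\cup I'$. The action on the circle is minimal, so finitely many translates of $O$ cover $\Gamma_k\cup\partial\Gamma_k$. Since $F(gy)\leq F(y)/F(g)$, it follows from (c) that $\sum_{x^{-1}\in O}F(x)^2=\infty$. By \eqref{eq-conf},
\[
\sum_{x^{-1}\in O}m\bigl(x(I\times I')\bigr)=\infty\:.
\]
Now the Gromov products between points of two different sets among $O,I,I'$ are bounded. So if $x^{-1}\in O$ and $(\xi,\xi')\in x(I\times I')$, then $x$ is within a bounded distance of the three sides of the triangle $(1,\xi,\xi')$. For a given pair $(\xi,\xi')$, the number of such $x$ is uniformly bounded. Hence the above sum is finite. This contradiction proves the claim.

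Thus $m$ is a probability on the circle such that $m(xA)=\int_AK(x^{-1},\xi)^2dm$. Suppose that there are two such probabilities. The positive and negative parts $m^\pm$ of their difference are nonzero, mutually singular, and satisfy the same rule. By minimality they have full support. Consider the shadows
\[
\cO(x)=x\cdot\{\xi\mid(x^{-1}|\xi)\leq r\}\:.
\]
For $r$ large, the set in braces contains a half-circle for every $x$, so its $m^\pm$-measure is bounded below. By (b), both $m^+(\cO(x))$ and $m^-(\cO(x))$ are comparable to $F(x)^2$. The shadows of the elements of length $n$ cover the circle with bounded multiplicity, and their diameters tend to $0$. Hence $m^+(A)\leq Cm^-(A')$ whenever $A$ is compact and $A'\supset A$ is open. This gives $m^+\leq Cm^-$, a contradiction.
\end{proof}

\begin{proposition}\label{pr-deriv}
There is a unique solution $\phi_\mu\geq0$ to \eqref{eq-bih}. It is symmetric, and $|\phi_\mu[b]|\leq\|b\|$ for all $b\in\ell^1(\Gamma_k)$. If $b$ is symmetric, then
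\[
\lambda(\mu+\eps b)=\rho+\eps\,\phi_\mu[b]+o(\eps)\qquad(\eps\to0^+)\:.
\]
\end{proposition}

\begin{proof}
Let $(v_n)_n$ be real unit vectors with $\langle\mu v_n,v_n\rangle\to\rho$. Then $\|\mu v_n-\rho v_n\|_2\to0$. So any limit point $\psi$ of the functions $x\mapsto\langle xv_n,v_n\rangle$ satisfies \eqref{eq-bih}. The same applies to the vectors $|v_n|$, for which the limit points are non-negative. With Lemma \ref{le-unique}, this gives $\phi_\mu$, its symmetry, the bound by $\|b\|$, and the inequality $\psi\leq\phi_\mu$. The function $\phi_\mu-\psi$ is non-negative, $\rho$-harmonic and vanishes at $1$, so it is zero. We have shown that $\langle bv_n,v_n\rangle\to\phi_\mu[b]$ for every such sequence $(v_n)_n$.

Testing on these vectors gives $\lambda(\mu+\eps b)\geq\rho+\eps\phi_\mu[b]$. Conversely, choose real unit vectors $v_\eps$ with $\langle(\mu+\eps b)v_\eps,v_\eps\rangle\geq\lambda(\mu+\eps b)-\eps^2$. Then $\langle\mu v_\eps,v_\eps\rangle\to\rho$, and $\lambda(\mu+\eps b)\leq\rho+\eps\langle bv_\eps,v_\eps\rangle+\eps^2$. The expansion follows.
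\end{proof}

\subsection{Transcendence}

\begin{theorem}\label{th-rho}
Let $\Gamma$ be a group containing $\Gamma_k$, $k\geq2$. Let $S$ be a finite symmetric generating set of $\Gamma$ containing $B_3\setminus\{1\}$. Then the spectral radius is not an algebraic function on $\cS(S)$.
\end{theorem}

\begin{proof}
Assume that it is. Then it is semi-algebraic. By continuity and homogeneity, $\|b\|$ is a semi-algebraic function of the symmetric $b\geq0$ supported in $S$. Adding a mass $c\geq0$ at the unit adds $c$ to the norm. So the same is true for the symmetric $b\geq0$ supported in $B_3$.

For $0<\eta<1$, set $\mu_\eta=(1-\eta)\mu_0+\eta\nu/(4k)$. Let $(z,t)\in\Omega$ with $z<\eta/(32k)$. Set $Z=Q^{-1}+(Q^{-1})^*$, so that $\|Z\|\leq6$ and $Z(1)>0$. For $0\leq r\leq2$ and $0\leq\eps\leq1/6$, consider
\[
b=r+Q^*(\mu_\eta+\eps Z-r)Q=r+Q^*(\mu_\eta-r)Q+\eps(Q+Q^*)\:.
\]
It is symmetric and supported in $B_3$, and it is non-negative by \eqref{eq-conj}. Since $Q$ is invertible, $\lambda(\mu_\eta+\eps Z)\leq r$ if and only if $\lambda(b)\leq r$. Therefore
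\[
\lambda(\mu_\eta+\eps Z)=\min\{r\in[0,2]\mid\|b\|\leq r\}
\]
is semi-algebraic in $(\eta,z,t,\eps)$. By Proposition \ref{pr-deriv}, its right derivative at $\eps=0$ is $2\phi_{\mu_\eta}[Q^{-1}]$. So there is a polynomial $P\neq0$ with $P(\eta,z,t,\phi_{\mu_\eta}[Q^{-1}])=0$ on the above domain. The polynomial $P(\eta,\cdot,\cdot,\cdot)$ is nonzero for all but finitely many $\eta$.

Let $\eta\to0$. We have $0\leq\phi_{\mu_\eta}\leq1$ and $\rho(\mu_\eta)\to\|\mu_0\|=1$. So every limit point of $\phi_{\mu_\eta}$ satisfies the assumptions of Lemma \ref{le-indicator}, and $\phi_{\mu_\eta}\to\mathbf 1_{\langle a\rangle}$. This contradicts Lemma \ref{le-limit}.
\end{proof}

\begin{corollary}\label{co-green}
Under the assumptions of Theorem \ref{th-rho}, let $\mu\in\cS(S)$ be generic. Then the Green function $\cG_\mu$ is not D-finite. In particular, it is transcendental over $\C(y)$.
\end{corollary}

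\begin{proof}
We show that, on any group, if $\cG_\mu$ is D-finite for one generic $\mu\in\cS(S)$, then $\rho$ is algebraic on $\cS(S)$. Once the order and the degree of a differential equation for $\cG_\mu$ are fixed, its coefficients are subject to linear equations over the polynomial ring generated over $\Q$ by the coordinates of $\mu$. So they can be chosen in this ring:
\[
\sum_{i=0}^dp_i(\mu,y)\,\cG_\mu^{(i)}(y)=0\:,\qquad p_d\neq0\:.
\]
The coefficient of each power of $y$ gives a polynomial identity over $\Q$ at a generic point. Hence the equation holds for every $\mu'\in\cS(S)$. By Pringsheim's Theorem, $1/\rho(\mu')$ is a singular point of $\cG_{\mu'}$. So $p_d(\mu',1/\rho(\mu'))=0$ for all $\mu'$.
\end{proof}

\begin{corollary}\label{co-char}
Let $\Gamma$ be a hyperbolic group which is a Coxeter group, the fundamental group of a closed orientable $3$-manifold, or a limit group. The following are equivalent.
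\par\quad (i) $\Gamma$ is virtually free.
\par\quad (ii) $\cG_\mu$ is algebraic for every finitely supported $\mu$.
\par\quad (iii) $\cG_\mu$ is D-finite for every finitely supported $\mu$.
\par\quad (iv) $\rho$ is algebraic on $\cS(S)$ for every finite symmetric generating set $S$.
\end{corollary}

\begin{proof}
The implication (i)$\Rightarrow$(ii) is in \cite{woes87}, and (ii)$\Rightarrow$(iii) is clear. The previous proof gives (iii)$\Rightarrow$(iv). If $\Gamma$ is not virtually free, it contains some $\Gamma_k$, $k\geq2$. This is due to \cite{GLR} for Coxeter groups, to \cite{KaMa} together with geometrization for $3$-manifolds, and to \cite{wilt} for limit groups. Theorem \ref{th-rho} then shows that (iv) fails.
\end{proof}

A positive answer to Gromov's question on surface subgroups would extend Corollary \ref{co-char} to all hyperbolic groups.

\section{The Drift for Arbitrary Generators}\label{se-drift}

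Let $\Gamma$ be a hyperbolic group containing $\Gamma_k$. The subgroup need not be quasi-convex. Let $|\cdot|$ be any word length on $\Gamma$, with distance $d$ and Gromov products $(x|y)_o$, the base point being $1$ when omitted. Fix a finite symmetric generating set $T\supset B_2$, and a finite symmetric set $S\supset T^3$. We follow the plan of Section \ref{se-rho}, with the following object in place of $\phi_\mu$.

\begin{definition}[Biharmonic length]
A {\em biharmonic length} for $\mu\in\cS(S)$ is a function $\Lambda$ on $\Gamma$ such that $\Lambda-|\cdot|$ is bounded and
\[
\forall x,\qquad\Lambda[x\mu]=\Lambda[\mu x]=\Lambda(x)+\gamma(\mu)\:.
\]
\end{definition}

We start with a standard estimate, proved here because we need it uniformly.

\begin{lemma}\label{le-dev}
The quantity $\sup_{n,y}\EE(X_n|y)$ is locally bounded on $\cS(S)$.
\end{lemma}

\begin{proof}
For $\eps>0$ small, the chain inequality used to build visual metrics \cite[Chapter 7]{GhHa} gives $e^{-\eps(v_0|v_n)_o}\leq C\sum_{m<n}e^{-\eps(v_m|v_{m+1})_o}$ for all points $o,v_0,\dots,v_n$, $n\geq1$. Let $1\leq r\leq|y|$, and let $o$ be the vertex at distance $r$ from $1$ on a geodesic $[1,y]$. If $(X_n|y)\geq r$, then $(1|X_n)_o$ is at most the hyperbolicity constant. The steps have length at most some $D$, so in that case $\sum_me^{-\eps d(o,X_m)}\geq1/C$.

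Choose $p>1$ such that $e^{-\eps|\cdot|}\in\ell^p(\Gamma)$. Using $|X_m|\leq Dm$ on the one hand, and H\"older's inequality with $\mu^m(x)\leq\rho(\mu)^m$ on the other, we get
\[
\EE\,e^{-\eps d(o,X_m)}\leq\min\bigl(e^{-\eps(r-Dm)},\ C\rho(\mu)^{m/p}\bigr)\:.
\]
Split the sum over $m$ at $r/(2D)$ and apply Markov's inequality. Then $\PP\{(X_n|y)\geq r\}$ decays exponentially in $r$. The bound is locally uniform, since $\rho$ is continuous and less than $1$.
\end{proof}

\begin{proposition}\label{pr-length}
Each $\mu\in\cS(S)$ has a biharmonic length $\Lambda$. It is symmetric, and unique up to an additive constant. The drift is continuous on $\cS(S)$. If $\mu+\eps\kappa\in\cS(S)$ for small $\eps>0$, then
\[
\gamma(\mu+\eps\kappa)=\gamma(\mu)+\eps\Lambda[\kappa]+o(\eps)\:.
\]
\end{proposition}

\begin{proof}
Let $(Y_m)_m$ and $(X_n)_n$ be independent walks with steps $\mu_1,\mu_2\in\cS(S)$. Set
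\begin{equation}\label{eq-average}
\Lambda^N(x)=\frac1{N^2}\sum_{0\leq m,n<N}\EE\bigl[\,|Y_mxX_n|-|Y_m|-|X_n|\,\bigr]\:.
\end{equation}
We have
\begin{equation}\label{eq-cancel}
|uxv|-|u|-|v|=|x|-2(x^{-1}|v)-2(u^{-1}|xv)\:.
\end{equation}
By Lemma \ref{le-dev}, $\Lambda^N-|\cdot|$ is bounded, uniformly in $N$ and locally uniformly in $\mu_1,\mu_2$. Let $\Lambda_{12}$ be a pointwise limit along a subsequence. Telescoping the sums in $m$ and in $n$ gives
\[
\Lambda_{12}[\mu_1x]=\Lambda_{12}(x)+\gamma(\mu_1)\:,\qquad\Lambda_{12}[x\mu_2]=\Lambda_{12}(x)+\gamma(\mu_2)\:.
\]
For $\mu_1=\mu_2$ this proves existence. Taking $x=1$, we get
\begin{equation}\label{eq-diff}
\gamma(\mu_2)-\gamma(\mu_1)=\Lambda_{12}[\mu_2-\mu_1]\:,
\end{equation}
which proves continuity.

The difference $f$ of two biharmonic lengths for $\mu$ is bounded, and harmonic on both sides. Such a function is constant, see \cite{kaim}. Let us recall why. With $\mu_1=\mu_2=\mu$, we have
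\[
\EE\bigl(f(Y_jX_n)-f(X_n)\bigr)^2=\EE f(X_{n+j})^2-\EE f(X_n)^2\:.
\]
So the bounded sequence $\EE f(X_n)^2$ is non-decreasing, and the left side tends to $0$ as $n\to\infty$. Hence $f(x)-f(1)=\EE[f(xX_n)-f(X_n)]\to0$ for every $x$ in the support of $\mu^j$. This proves uniqueness. Applying it to $x\mapsto\Lambda(x^{-1})$ gives symmetry.

Finally, take $\mu_1=\mu$ and $\mu_2=\mu+\eps\kappa$. When $\eps\to0$, every limit point of $\Lambda_{12}$ is a biharmonic length for $\mu$. As $\kappa$ has total mass $0$, the expansion follows from \eqref{eq-diff}.
\end{proof}

For $0<\eta<1$, we now set $\mu_\eta=(1-\eta)\mu_0+\eta U_T$, where $U_T$ is the uniform distribution on $T$. Let $\Lambda_\eta$ be a biharmonic length for $\mu_\eta$ obtained as a limit of \eqref{eq-average}, and set $M_\eta=1-\Lambda_\eta(1)\geq1$.

\begin{lemma}\label{le-degen}
On $\Gamma_k$, the functions $f_\eta=1-(\Lambda_\eta-\Lambda_\eta(1))/M_\eta$ are bounded in absolute value by $C(1+|x|_\Sigma)$, and they converge pointwise to $\mathbf 1_{\langle a\rangle}$ when $\eta\to0$.
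\end{lemma}

\begin{proof}
For $u\in\Gamma$, let $h_u\in\ell^2(\Gamma)$ be the indicator of the $R$-neighborhood of a chosen geodesic $[1,u]$. For $R$ large enough, thinness of triangles gives
\[
(u|v)\leq\langle h_u,h_v\rangle\leq C\bigl(1+(u|v)\bigr)\:,\qquad(u|xv)\leq\langle h_u,h_x+xh_v\rangle\:.
\]
Set $h=N^{-1}\sum_{n<N}\EE h_{X_n}$. Since $\mu_\eta$ is symmetric, $Y_m^{-1}$ has the law of $X_m$. So \eqref{eq-cancel} gives
\[
\|h\|_2^2\leq C\bigl(1-\Lambda^N(1)\bigr)\:,\qquad
0\leq|x|-\Lambda^N(x)\leq2\langle h,\,h_{x^{-1}}+h_x+xh\rangle\:.
\]
Use the Cauchy--Schwarz inequality and pass to the limit in $N$. The function $\phi_\eta=(|\cdot|-\Lambda_\eta)/M_\eta$ is non-negative, and for all finitely supported $b\geq0$,
\begin{equation}\label{eq-temp}
\phi_\eta[b]\leq C\|b\|+CM_\eta^{-1/2}\sum_xb(x)\sqrt{1+|x|}\:,
\end{equation}
with $C$ independent of $\eta$.

We have $\gamma(\mu_\eta)\to0$, since $\gamma$ is an infimum of continuous functions and $\gamma(\mu_0)=0$. We claim that $M_\eta\to\infty$. Otherwise, by \eqref{eq-temp}, some limit point $\Lambda_0$ of $\Lambda_\eta$ satisfies $\Lambda_0(x)\geq|x|-C\sqrt{1+|x|}$ and $\Lambda_0[x\mu_0]=\Lambda_0(x)$. Then $j\mapsto\Lambda_0(a^j)$ is affine and tends to $+\infty$ at both ends of $\Z$, which is absurd.

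It follows that every limit point of $\phi_\eta$ is also one of $-\Lambda_\eta/M_\eta$. So it takes the value $1$ at the unit, and it is $\mu_0$-harmonic on both sides. By \eqref{eq-temp} and Lemma \ref{le-indicator}, its restriction to $\Gamma_k$ is $\mathbf 1_{\langle a\rangle}$. We conclude by noting that $f_\eta=\phi_\eta+(1-|\cdot|)/M_\eta$, and that $|x|\leq C|x|_\Sigma$ on $\Gamma_k$.
\end{proof}

\begin{theorem}\label{th-drift}
Let $\Gamma$ be a hyperbolic group containing $\Gamma_k$, $k\geq2$. Let $T\supset B_2$ be a finite symmetric generating set, and let $S\supset T^3$ be finite and symmetric. Then, for any word length on $\Gamma$, the drift is not an algebraic function on $\cS(S)$.
\end{theorem}

\begin{proof}
Let $(z,t)\in\Omega$ with $z<\eta/(8\,\#T)$, and let $q=1+z(4k-2+t+t^{-1})$ be the total mass of $Q$. Set
\[
\mu'=1+Q^*(\mu_\eta-1)Q\:,\qquad\Lambda'(x)=q^2\Lambda_\eta\bigl[(Q^*)^{-1}xQ^{-1}\bigr]\:.
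\]
The element $\mu'$ is symmetric, has mass $1$, and is supported in $T^3$. By \eqref{eq-conj}, $\mu'\geq\mu_\eta/2$. So $\mu'\in\cS(S)$, and its support contains $T$.

Since $Q^{-1}$ has mass $1/q$ and exponential tails, $\Lambda'-|\cdot|$ is bounded. Moreover,
\[
\Lambda'[x(\mu'-1)]=q^2\Lambda_\eta\bigl[(Q^*)^{-1}xQ^*(\mu_\eta-1)\bigr]=q^2\gamma(\mu_\eta)\:,
\]
and likewise $\Lambda'[(\mu'-1)x]=q^2\gamma(\mu_\eta)$. Iterating, we get $\gamma(\mu')=q^2\gamma(\mu_\eta)$. So $\Lambda'$ is a biharmonic length for $\mu'$.

The element $\kappa=Q+Q^*-2q^{-1}Q^*Q$ is symmetric, has mass $0$, and is supported in $B_2\subset T$. By Proposition \ref{pr-length}, the derivative of the drift at $\mu'$ in the direction $\kappa$ is
\[
\Lambda'[\kappa]=2q^2\bigl(\Lambda_\eta-\Lambda_\eta(1)\bigr)[Q^{-1}]=2q^2M_\eta\bigl(q^{-1}-f_\eta[Q^{-1}]\bigr)\:.
\]
Assume that the drift is algebraic. Being continuous, it is semi-algebraic, so this derivative is semi-algebraic in $(\eta,z,t)$ and satisfies a nontrivial polynomial identity. Now $q$ is rational in $(z,t)$, and $M_\eta$ does not depend on $(z,t)$. Hence, for all but finitely many $\eta$, the function $f_\eta[Q^{-1}]$ satisfies a nontrivial polynomial identity of bounded degree on an open subset of $\Omega$. By Lemma \ref{le-degen}, this contradicts Lemma \ref{le-limit}.
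\end{proof}

A mass $c$ at the unit only multiplies the drift by $1-c$. So the theorem remains true when the unit is removed from $S$.

\end{document}
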